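\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Mbar}{{\overline M}}
\newcommand{\pt}{{\rm pt}}
\newcommand{\vir}{{\rm vir}}
\newcommand{\ev}{{\rm ev}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\title[Stable arcs and the Koll\'ar--Ruan theorem]{Global normal cones,
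stable arcs and the Koll\'ar--Ruan theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

The virtual fundamental class of the space of stable maps to a smooth
projective variety $X$ can be written down from a cone and a vector
bundle \cite{BF}, \cite{Si}, and the construction works over any field
\cite{AO}, \cite{Po}. One would like to know what the resulting numbers
say about $X$. In characteristic zero the basic answer is the theorem of
Koll\'ar \cite[Thm.~4.2.10]{Ko} and Ruan \cite{Ru}: $X$ is uniruled if
and only if some genus zero Gromov--Witten (GW-) invariant of positive
degree with a point insertion is nonzero. By \cite{BDPP} both conditions
mean that the canonical class $K_X$ is not pseudo-effective.

In positive characteristic uniruledness and the canonical class part
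ways, for there are unirational varieties of general type \cite{Sh}.
Blowing up a point on such a variety one even finds stable maps through a
general point of arbitrarily large expected dimension. If GW-invariants
are to follow the canonical class, then the virtual counts of all these
curves have to vanish. We prove that they do, in every dimension. No
minimal model, resolution of singularities or lifting is assumed.

For a numerical curve class $\beta\neq0$, an integer $j\ge0$ and Chow
classes $\alpha_1,\dots,\alpha_r$ on $X$ put
\[
 \langle\psi^j\pt,\alpha_1,\dots,\alpha_r\rangle_\beta
 =\int_{[\Mbar_{0,r+1}(X,\beta)]^\vir}
 \psi_0^j\,\ev_0^*(\pt)\prod_{i=1}^r\ev_i^*\alpha_i .
\]

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety over an algebraically closed field
of any characteristic, and $H$ a nef $\mathbb R$-divisor such that
$K_X+H$ is pseudo-effective. If the $\alpha_i$ have positive codimension,
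then
\[
 \langle\psi^j\pt,\alpha_1,\dots,\alpha_r\rangle_\beta=0
 \qquad\text{whenever}\quad j+2>H\cdot\beta .
\]
In particular, if $K_X$ is pseudo-effective, all these invariants vanish.
\end{theorem}

The bound is attained on $\PP^n$ in every degree. For varieties that lift
to characteristic zero the last assertion has a converse
(Corollary~\ref{lift}). For them the Koll\'ar--Ruan theorem thus holds
with ``uniruled'' replaced by ``$K_X$ not pseudo-effective''. We do not
prove the converse for varieties that do not lift, and we only treat
algebraic insertions.

Invariants with a point insertion have recently been studied over
$\mathbb C$ in \cite{OA} and \cite{Wu}, by estimating the dimension of
boundary strata. These arguments, like those of Koll\'ar and Ruan, rest on
the fact that rational curves through a very general point are free. In
our situation there may be no free curves at all, and two things have to
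be done instead.

First we remove the obstructions on one component of the domain, by asking
the map to land in $X$ only on finitely many formal discs of that
component and on the trees attached to them. We call such objects stable
arcs. They have a moduli stack of finite type with a global normal cone
(Section~2). Its equations are modelled on Drinfeld's proof of the
Grinberg--Kazhdan theorem \cite{Dr}, combined with Givental's graph spaces
\cite{Gi}, and it factorizes as spaces of based maps do \cite{FM}. The
ordinary stable maps are the fixed points of a torus action (Section~3).
An effective adjoint divisor forces every stable arc of the relevant
degree to carry a tree of negative adjoint degree.

Second, such a tree has too many virtual parameters, but this does not
show in the dimension of the stratum, because other trees may have too
few. So we decompose the normal cone, not the moduli space, and push
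down one tree at a time (Section~4). Decomposing a virtual class by
components of its cone is familiar from genus one \cite{CL}. The push-down,
explained in Section~1, is in the spirit of the going down of cones in
\cite{Si} and of Manolache's virtual push-forward \cite{Ma2}. In one
borderline case the dimension count leaves a multiplicity undetermined,
and an induction shows that it is zero.

Some conventions. The ground field $k$ is algebraically closed, test rings
are of finite type over $k$, and points are closed points. Our stacks are
quotient stacks of finite type with finite diagonal. They need not be
Deligne--Mumford. Chow groups are taken with rational coefficients, in the
sense of \cite{EG1}, \cite{Kr}; for proper push-forward and Gysin maps in
this setting see \cite[App.~B]{Po}. We write $T=\mathbb G_m$ and
$A^*_T(\pt)=\QQ[z]$.

\section{Cones}

\subsection{Virtual classes of substacks}
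Let $Y$ be a locally closed substack of a smooth pure-dimensional stack
$\cA$, with conormal sheaf $\cI/\cI^2$. Let $F$ be a vector bundle on $Y$
with a surjection $F^\vee\to\cI/\cI^2$. The normal cone $C_{Y|\cA}$ is
then a cone in $F$ of pure dimension $\dim\cA$, and we put
\begin{equation}\label{siebert}
 [Y,F]:=0_F^![C_{Y|\cA}]
 =\big\{c(F)\cap s(C_{Y|\cA})\big\}_{\dim\cA-\rk F}.
\end{equation}
The second expression (\cite[Expl.~4.1.8]{Fu}, \cite[\S4]{Si}) shows that
this class does not depend on the surjection. If $i:\cB\to\cA$ is the
inclusion of a smooth closed substack, then Vistoli's rational equivalence
\cite{Vi} gives
\begin{equation}\label{basechange}
 i^![Y,F]=[Y\cap\cB,F],
\end{equation}
where the right-hand side is formed in $\cB$; see \cite[Prop.~7.2]{BF},
\cite{Ma1}. Both formulas also hold $T$-equivariantly.

For $X\subset\PP^N$ with normal bundle $N_X$, the virtual class of
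$\Mbar_{0,r+1}(X,\beta)$ is of this form. The ambient stack is the smooth
stack of stable maps to $\PP^N$, and $F$ has fibres $H^0(C,f^*N_X)$
(\cite{Si}, \cite{KKP}, \cite{Ma1}).

\subsection{Going down along a proper morphism}
Let $p:Y\to Y'$ be proper and
\[
 0\longrightarrow F''\longrightarrow F\longrightarrow p^*F'\longrightarrow0
\]
an exact sequence of vector bundles on $Y$. Let $W\subset F'$ be closed,
with preimage $\tilde W\subset F$. Then $\tilde W\to W\times_{Y'}Y$ is a
torsor under $F''$, so flat pull-back along it is bijective on Chow groups
\cite{Kr}. Its inverse, followed by push-forward to $W$, defines
\[
 p_!:A_j(\tilde W)\longrightarrow A_{j-\rk F''}(W).
\]

\begin{lemma}\label{down}
We have $p_*\circ0_F^!=0_{F'}^!\circ p_!$. Moreover $p_!$ commutes with
enlarging $W$, with \'etale base change of $Y'$, and with exterior
product by a fixed cycle.
\end{lemma}

\begin{proof}
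If $\xi$ is the pull-back of a class $\xi'$ on $p^*F'$, then
$0_F^!\xi=0^!_{p^*F'}\xi'$, and Gysin maps commute with $p_*$. The other
assertions hold for flat pull-back and for proper push-forward separately.
\end{proof}

The construction is equivariant if the data are. Recall that $A_j^T(W)=0$
for $j>\dim W$, while for $j=\dim W$ this group is freely generated by the
components of top dimension. In these degrees the vanishing of a class can
therefore be tested \'etale locally, and without regard to $T$.

\section{Stable arcs}

Let $X\subset\PP^N$ have dimension $n$ and codimension $m$, and write
$K=K_X$, $L=\cO_X(1)$. Choose homogeneous coordinates $(x_0,x',x'')$ such
that, in the chart
\[
 y=(y',y'')=(x'/x_0,\,x''/x_0)\in\Aff^n\times\Aff^m=\Aff^N,
\]
the projection $y'$ is generically \'etale on $X$. We fix the following
data.
\begin{itemize}
\item Forms $\Phi=(\Phi_1,\dots,\Phi_{m'})$ of one degree $a\ge2$ that
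generate the ideal sheaf of $X$. We put $\Psi=(\Phi_1,\dots,\Phi_m)$ and
$J=\partial\Psi/\partial x''$, and number the forms so that $\det J$ does
not vanish identically on $X$.
\item A matrix $S$ of forms of degree $a'-a>0$ whose kernel on
$\cO_X(a)^{m'}$ is the subbundle $d\Phi(N_X)$. We put $\ell=a+a'$.
\item A form $h$, not identically zero on $X$, such that $\Psi$ cuts out
$X$ in $\{h\ne0\}$. We may ask $h$ to vanish on any given divisor of $X$.
\end{itemize}
Put $g=h\det J$, $e=\deg g$ and $X^\circ=X\setminus\{x_0g=0\}$. The
translations of $\Aff^N$ act on $\PP^N$ and on $\cO(1)$. In particular the
$\partial/\partial y_i$ are global vector fields, and the
$\partial/\partial y''_i$ give a frame of $N_X$ over $X^\circ$.

\subsection{Based maps}
For $d\ge0$ and a finite set $I$ let $\cG_{d,I}$ be the stack of
$I$-marked genus zero stable maps $(\rho,f):C\to\PP^1\times\PP^N$ of
bidegree $(1,d)$ such that $\rho$ is an isomorphism over a neighbourhood
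of $\infty$, and the point over $\infty$ is unmarked and maps to $y=0$. It
is smooth of dimension $(N+1)d+|I|$, and maps with smooth domain are
dense. Let $t$ be the coordinate on $\PP^1\setminus\infty$ and $t_i$ its
value at the $i$-th marked point. The component of $C$ that dominates
$\PP^1$ is the \emph{main component}, and the positive-dimensional fibres
of $\rho$ are the \emph{bubbles}.

For $j\ge1$ consider the $\cO[t]$-module $M_j=\rho_*f^*\cO(j)|_{\Aff^1}$.
It is flat over $\cG_{d,I}$ and commutes with base change, since
$R^1\rho_*$ vanishes. The map $x_0^j:\cO[t]\to M_j$ is injective on fibres
and bijective near $\infty$. Its cokernel $\bar M_j$ is thus a vector
bundle on $\cG_{d,I}$, of rank $jd$.

Let $P_0$ be the characteristic polynomial of $t$ on $\bar M_1$. For
smooth $C$ this is the monic denominator of $f$. Hence for $\xi\in M_j$
the function $\tau(\xi)=P_0^j\xi/x_0^j$ on $\cG_{d,I}\times\Aff^1$ is
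regular outside codimension two, and so it is regular. We obtain
\begin{equation}\label{tau}
 \tau:M_j\to\cO[t],\qquad
 x_0^j\,\tau(\xi)=P_0^j\,\xi,\qquad \tau(x_0^j)=P_0^j .
\end{equation}
The vector $P=\tau(x',x'')$ consists of polynomials of degree less than
$d$, and $f=P/P_0$ on the main component. A bubble of degree $d_1$ over
$t_*$ contributes the common factor $(t-t_*)^{d_1}$ to $P_0$ and $P$. All
bubbles lie over zeros of
\[
 \Pi=P_0\prod_{i\in I}(t-t_i).
\]
The morphism $(P_0,P,(t_i))$ from $\cG_{d,I}$ to affine space is
Givental's contraction \cite{Gi}. It is proper: if these data extend over
a discrete valuation ring, then the map extends near $\infty$, so the
stable limit lies in $\cG_{d,I}$.

Given an $A$-valued point of $\cG_{d,I}$ and a monic multiple $Q\in A[t]$
of $\Pi$, let $\hat A$ be the $Q$-adic completion of $A[t]$. Let
$\hat C=C\times_{\PP^1_A}{\rm Spec}\,\hat A$ and
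$\hat M_j=M_j\otimes_{A[t]}\hat A=H^0(\hat C,f^*\cO(j))$. By
\emph{torsion} we mean elements killed by a power of $Q$. As $Q$ is not a
zero divisor in $\hat A$, (\ref{tau}) gives at once:

\begin{lemma}\label{torsion}
The submodule $Q^j\hat M_j$ maps to zero in
$\hat M_j/x_0^j\hat A=\bar M_j$, and the torsion of $\hat M_j$ injects
into $\bar M_j$.\qed
\end{lemma}

For $v\in\hat A^N$ we write $f+v:\hat C\to\PP^N$ for the translate of $f$
by $v$.

\subsection{The equations}
For $b\ge0$ let $\cA=\cA_{d,I,b}$ be the smooth stack of triples
$(f,q,\bar v)$, where $f\in\cG_{d,I}$, $q$ is a monic polynomial of degree
$b$, and
\[
 \bar v\in(\cO[t]/Q^\ell)^N,\qquad Q:=\Pi\,q .
\]
Let $Z$ be the affine space of the data $(P_0,P,(t_i),q,\bar v)$. The
projection $\pi:\cA\to Z$ is proper. For a lift $v\in\hat A^N$ of $\bar v$
put $u=(P_0,P+P_0v)$. Unless stated otherwise $v$ is the polynomial lift
of degree less than $\ell\deg Q$. We regard $\hat A^m$ as the
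$y''$-summand of $\hat A^N$.

\begin{defi}\label{arc}
An $A$-valued point of $\cA$ is a \emph{stable arc} in $X$ if
\begin{enumerate}
\item[(i)] $g(u)$ is $q$ times a unit of $\hat A$, and
\item[(ii)] there is $w\in Q^a\hat A^m$ such that $\hat f=f+v+w$ maps
$\hat C$ into $X$.
\end{enumerate}
\end{defi}

Put $B=\prod_{i}(t-t_i)\cdot h(u)\cdot{\rm adj}\,J(u)$, so that
$B\,P_0J(u)=\Pi\,g(u)$. On $\cA$ we have a vector bundle and a section,
\[
 \cE=\cO[t]/q\ \oplus\ (\cO[t]/Q^{a+1})^m\ \oplus\ \bar M_a^{\,m'},
 \qquad s=\big(g(u),\ B\,\Psi(u),\ \Phi(f+v)\big).
\]
The section does not depend on the lift $v$; for the last entry use
Lemma~\ref{torsion}. The entries $s_1$ and $s_2$ come from $Z$. Let
$Z^\circ\subset Z$ be the open set where the Euclidean quotient of $g(u)$
by $q$ is prime to $Q$, and $V=\{s_1=s_2=0\}\subset Z^\circ$.

\begin{prop}\label{equations}
The stable arcs form the zero locus $\cP=\cP_{d,I,b}$ of $s$ in
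$\pi^{-1}(Z^\circ)$, whichever lift $v$ is used in Definition~\ref{arc}.
In particular $\pi:\cP\to V$ is proper. The correction $w$ is unique and
depends only on the image in $V$ and on $v$. Changing $v$ modulo $Q^\ell$
changes $w$ modulo $Q^{\ell-1}$.
\end{prop}

\begin{proof}
Condition (i) says that $s_1=0$ and that we are over $Z^\circ$. For
$w=Q^aw_1$ put $\hat u=(P_0,P+P_0(v+w))$. Taylor expansion gives
\begin{equation}\label{newton}
 B\,\Psi(\hat u)=B\,\Psi(u)+\Pi\,g(u)\,w+Q^{2a}R(w_1),
\end{equation}
with $R$ a polynomial over $\hat A$. Assume (i), so that $\Pi g(u)=Q\eta$
for a unit $\eta$, and $B$ is injective. Then $\Psi(\hat u)=0$ forces
$s_2=0$. If $s_2=0$, the equation $\Psi(\hat u)=0$ reads
\[
 \eta\,w_1=-Q^{-a-1}B\,\Psi(u)-Q^{a-1}R(w_1).
\]
This has exactly one solution, by successive approximation, and the
dependence on $v$ can be read off.

For this solution $g(\hat u)$ is again $q$ times a unit. So $\hat f$ lands
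in $X^\circ$ after inverting $Q$, that is, $\Phi(\hat f)$ is torsion. By
Lemma~\ref{torsion} its class in $\bar M_a^{\,m'}$ is $s_3$, and it
vanishes if and only if $s_3$ does. Finally, (ii) implies
$\Psi(\hat u)=\tau(\Psi(\hat f))=0$.
\end{proof}

Evaluating $\hat f$ at the marked points gives morphisms $\ev_i:\cP\to X$.

\subsection{The global normal cone}
For a stable arc over $A$ put
\[
 \cN=H^0(\hat C,\hat f^*N_X),\qquad F=A[t]/q\ \oplus\ \cN/Q^a\hat A^m ,
\]
where $\hat A^m$ maps to $\cN$ by the fields $\partial/\partial y''_i$.
This map becomes bijective on inverting $Q$, so each $\nu\in\cN$ has
coordinates $\bar\nu\in\hat A[1/Q]^m$. They satisfy
\[
 B\,\tau(d\Psi(\nu))=\Theta\,\bar\nu,\qquad\Theta:=B\,P_0J(\hat u).
\]
As $\Theta$ is $Q$ times an invertible matrix, we have
$\bar\nu\in Q^{-1}\hat A^m$. Define
\[
 \iota:F\longrightarrow\cE|_\cP,\qquad
 \iota(c,\nu)=\big(c,\ \Theta\bar\nu-\Pi\,c\,w,\ d\Phi(\nu)\big).
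\]

\begin{prop}\label{cone}
\begin{enumerate}
\item $F$ is a vector bundle on $\cP$, and $\iota$ makes it a subbundle of
$\cE|_\cP$.
\item The surjection $\cE^\vee|_\cP\to\cI/\cI^2$ defined by $s$ factors
through $F^\vee$. Hence $C_{\cP|\cA}\subset F$.
\item At each point the image of $\iota$ is independent of the lift $v$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The curve $\hat C$ is flat over $A$, and $H^1(\hat C,\hat f^*N_X)=0$
because $N_X$ is globally generated. So $\cN$ is a finite
$\hat A$-module, flat over $A$ and compatible with base change. The map
$Q^a\hat A^m\to\cN$ is injective on fibres. Its cokernel is therefore flat
over $A$. It is also torsion, hence finite over $A$, hence locally free.

Suppose $\iota(c,\nu)=0$ at a point. Then $c=0$ and
$\bar\nu\in Q^a\hat A^m$. Subtracting $\bar\nu$ we may assume that $\nu$
is torsion. Lemma~\ref{torsion} gives $d\Phi(\nu)=0$, so $\nu=0$.

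(2) Work on an affine chart of the first infinitesimal neighbourhood of
$\cP$, and lift $w$ there to a multiple of $Q^a$. The resulting map
$\hat f$ pulls the ideal of $X$ back into $\cI/\cI^2$ times the structure
sheaf. This defines $\nu\in\cN\otimes\cI/\cI^2$ with
$\Phi(\hat f)=d\Phi(\nu)$. By (\ref{newton}) and Lemma~\ref{torsion},
$s=\iota(s_1,\nu)$.

(3) The maps $\hat f_1,\hat f_2$ belonging to two lifts differ by a
translation divisible by $Q^{\ell-1}$. Given $\nu_1$ along $\hat f_1$, let
$\nu_2$ be the normal field along $\hat f_2$, defined where $Q\ne0$, with
$\bar\nu_2=\bar\nu_1$. Both $\bar\nu_1$ and the coordinates $y$ of the two
maps have denominator dividing $Q$. Since
$\partial\Phi(1,y)/\partial y''$ has degree at most $a-1$,
\[
 d\Phi(\nu_2)=d\Phi(\nu_1)+x_0^a\,\delta,\qquad
 \delta\in Q^{\ell-a}\hat A^{m'}=Q^{a'}\hat A^{m'} .
\]
The right-hand side is a section $\xi$ on all of $\hat C$. The entries of
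$S(\hat f_2)\xi$ are torsion. They also lie in $Q^{a'}\hat M_{a'}$,
because $S(\hat f_1)\,d\Phi(\nu_1)=0$. By Lemma~\ref{torsion} they vanish,
so $\nu_2$ extends to $\hat C$. As $\ell-2\ge a+1$, we have
$\iota(c,\nu_2)=\iota(c,\nu_1)$.
\end{proof}

\subsection{Factorization}
Let $\cA_1,\cA_2$ be stacks as above whose indices add up to $(d,I,b)$,
and let $U\subset\cA_1\times\cA_2$ be the open substack where $Q_1$ and
$Q_2$ are coprime. Define $U\to\cA$ by
\[
 C=C_1\times_{\PP^1}C_2,\qquad f=f_1+f_2,\qquad q=q_1q_2,
\]
together with $\bar v\equiv\bar v_1-f_2$ modulo $Q_1^\ell$ and
$\bar v\equiv\bar v_2-f_1$ modulo $Q_2^\ell$. This makes sense because,
away from the zeros of $Q_j$, the map $f_j$ is a regular function of $t$
with values in $\Aff^N$.

\begin{prop}\label{factor}
The morphism $U\to\cA$ is representable and \'etale. Under it $\cP$,
$\cE$ and $C_{\cP|\cA}\subset\cE$ pull back to the products of the
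corresponding objects on $\cA_1$ and $\cA_2$. So does $F\subset\cE$ over
$\cP_{\rm red}$.
\end{prop}

\begin{proof}
By partial fractions and the Chinese remainder theorem, a lift to $U$ is
the same as a factorization of $Q$ into coprime monic factors that
distributes $d$, $I$ and $b$ as prescribed. Such factorizations form an
\'etale functor by Hensel's lemma. Over $U$ we have
$\hat A=\hat A_1\times\hat A_2$. On the first factor $f+v=f_1+v_1$ for a
lift $v_1$ of $\bar v_1$, and $u,B,\Pi,q$ are unit multiples of
$u_1,B_1,\Pi_1,q_1$; likewise on the second. After rescaling the first two
summands of $\cE$ by the resulting units, $s$ and $\iota$ become direct
sums. That $v_1$ and $v_2$ are not the polynomial lifts does not matter,
by Propositions~\ref{equations} and~\ref{cone}(3).
\end{proof}

\section{Degrees and fixed points}

\subsection{Degrees}
At a point of $\cP$ the main component of $\hat C$ is a finite union of
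formal discs, and $\hat f$ maps their generic points to $X^\circ$. For a
divisor $D$ on $X$ supported outside $X^\circ$ let $\deg_0D$ be the sum of
the orders of $\hat f^*D$ on these discs. Let $H_\infty=X\cap\{x_0=0\}$
and $\omega=dy'_1\wedge\dots\wedge dy'_n$. If the bubbles have classes
$\beta_1,\beta_2,\dots$ in $X$, then
\begin{equation}\label{degrees}
 d=\deg_0H_\infty+\sum L\cdot\beta_j,\qquad\text{and we put}\quad
 \kappa=\deg_0\dv\omega+\sum K\cdot\beta_j .
\end{equation}
Write $\sigma=(N\ell-ma)\deg Q$.

\begin{lemma}\label{constant}
\begin{enumerate}
\item $\dim\cA-\rk F=\sigma+|I|-\kappa$. In particular $\kappa$ is locally
constant on $\cP$.
\item For a unit $\varphi$ on $X^\circ$, the function $\deg_0\dv\varphi$
is locally constant on $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Restriction to the main component maps $\cN$ onto a module $\cN_0$,
with kernel of dimension
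$\sum c_1(N_X)\cdot\beta_j=\sum(K+(N+1)L)\cdot\beta_j$. The degeneracy
divisor of the frame $\partial/\partial y''$ of $N_X$ is
$\dv\omega+(N+1)H_\infty$, so that
\begin{equation}\label{length}
 \dim\cN_0/\hat A^m=\deg_0\dv\omega+(N+1)\deg_0H_\infty .
\end{equation}
Hence $\rk F=b+ma\deg Q+\kappa+(N+1)d$. On the other hand
$\dim\cA=(N+1)d+|I|+b+N\ell\deg Q$.

(2) Write $\varphi=G/(x_0g)^j$ and $\varphi^{-1}=G'/(x_0g)^j$ with forms
$G,G'$. Then $G(\hat u)G'(\hat u)$ is a unit times $(P_0q)^{2j}$. So
$\hat A/G(\hat u)$ and $\hat A/G'(\hat u)$ are finite over $A$. Their
fibre dimensions are upper semicontinuous with constant sum, hence locally
constant. The first of them is $\deg_0\dv\varphi+j(d+b)$.
\end{proof}

\subsection{Stable maps as fixed points}
Call $\cA_{d,I,b}$ \emph{standard} if $d\ge1$ and $b=ed$, and assume this
now. The torus $T$ acts by rescaling $t$, monic polynomials being
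renormalized. All constructions are equivariant, if $\cE$ is linearized so
that $s$ is invariant.

The fixed locus $Z^T=\Aff^N$ is given by $P_0=t^d$, $P=0$, $t_i=0$,
$q=t^b$ and $v$ constant, and it meets $V$ in $X^\circ$. The localization
theorem \cite{EG2} therefore yields a homomorphism
\[
 \mu:A_*^T(V)\longrightarrow A_*(X^\circ)[z^{\pm1}]\longrightarrow
 \QQ[z^{\pm1}],
\]
where the second arrow takes the coefficient of $[X^\circ]$.

Fix classes $\alpha_i\in A^{c_i}(X)$ with $c_i\ge1$, and write
$\alpha_I=\prod_{i\in I}\ev_i^*\alpha_i$. A \emph{type} is a triple
$\theta=(d,\kappa,I)$. Its \emph{index} is
\[
 \chi(\theta)=-\kappa-\sum_{i\in I}(c_i-1).
\]
If $L\cdot\beta=d$ and $K\cdot\beta=\kappa$, then for reasons of dimension
$\langle\psi^j\pt,(\alpha_i)_{i\in I}\rangle_\beta$ can only be nonzero
when $j+2=\chi(\theta)$. Let $\langle\theta\rangle$ be the sum of these
invariants over all such $\beta$, with $\langle\theta\rangle=0$ if
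$\chi(\theta)<2$.

\begin{prop}\label{localize}
Let $\cP'\subset\cP$ be an open and closed substack on which $\kappa$ is
constant, and which contains all points of $\cP$ over $Z^T$ with that
value of $\kappa$. Then $\mu\,\pi_*(\alpha_I\cap[\cP',F])$ is
$\langle\theta\rangle$ times a nonzero Laurent monomial in $z$.
\end{prop}

\begin{proof}
We argue as in \cite{GP}. Over $Z^T$ the main component is constant, and
one bubble at $t=0$ carries the whole degree and all markings. These
points form a smooth closed substack $i:\cB\to\cA$ with trivial
$T$-action. Translating the bubble by $v$ identifies $\cB$ with
$\ev_0^{-1}(\Aff^N)\subset\Mbar_{0,I\cup\{0\}}(\PP^N,d)$. The normal
bundle of $\cB$ is made up of the smoothing of the node and of trivial
bundles of nonzero weight. With a suitable sign of $z$, its Euler class is
a nonzero monomial times $z-\psi_0$.

By Definition~\ref{arc}, $\cP\cap\cB$ is the stack of stable maps to $X$
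with $\ev_0\in X^\circ$. There
$\cN=H^0(C_1,\hat f^*N_X)\oplus t\hat A^m$, with $C_1$ the bubble. The
summand $\cO[t]/t^b$ of $F$ has nonzero weights, since $g(u)$ has the same
weight as $t^b$. So the fixed part of $F|_{\cP\cap\cB}$ has fibres
$H^0(C_1,\hat f^*N_X)$, and the moving part is a sum of nontrivial
characters. By (\ref{basechange}) and (\ref{siebert}), $i^![\cP',F]$ is a
nonzero monomial times the usual virtual class of $\cP'\cap\cB$.

Over $Z\setminus Z^T$ a power of $z$ vanishes. So, after inverting $z$,
the class $[\cP',F]$ is the push-forward of a class on $\cP'\cap\cB$. By
the self-intersection formula this class is $i^![\cP',F]$ divided by the
Euler class above. Multiply by $\alpha_I$, expand $1/(z-\psi_0)$ and push
forward by $\ev_0$.
\end{proof}

\section{Removing a bubble}

In Sections~4.1 and~4.2 we assume that $K+\varepsilon L$ is
$\QQ$-linearly equivalent to an effective $\QQ$-divisor $E$, for some
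rational $\varepsilon>0$. We choose $h$ to vanish on $E$. Then a positive
multiple of $E-\dv\omega-\varepsilon H_\infty$ is the divisor of a unit
$\varphi$ on $X^\circ$.

\subsection{Decomposition of the cone}
Call a type $\theta=(d,\kappa,I)$ \emph{negative} if $d\ge1$ and
$\chi(\theta)>\varepsilon d$. Then $\chi(\theta)\ge1$. A bubble of class
$\beta'$ with markings $I'$ has type $(L\cdot\beta',K\cdot\beta',I')$;
note that its index is at most $0$ if $\beta'=0$.

Let $\theta$ be negative. In the standard $\cP_{d,I,ed}$ let $\cP_\theta$
be the locus where $\kappa$ has the given value and $\deg_0\dv\varphi=0$.
It is open and closed by Lemma~\ref{constant}, and
Proposition~\ref{localize} applies to it.

\begin{lemma}\label{bad}
Every point of $\cP_\theta$ has a bubble of negative type.
\end{lemma}

\begin{proof}
By (\ref{degrees}),
$\kappa+\varepsilon d=\deg_0E+\sum(K+\varepsilon L)\cdot\beta_j$. Now
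$\deg_0E\ge0$, and $c_i\ge1$ for the markings on the main component. Thus
\[
 0>\varepsilon d-\chi(\theta)\ge
 \sum\big(\varepsilon d_j-\chi(\theta_j)\big),
\]
where $\theta_j=(d_j,\kappa_j,I_j)$ are the types of the bubbles.
\end{proof}

Let $\theta'=(d',\kappa',I')$ be negative. Let $\Delta$ be the stack of
points of $\cA$ together with a node that separates a tail $C''$ of degree
$d'$, with markings $I'$, from the main component. The morphism
$\Delta\to\cA$ is finite and unramified. Deleting the tail, stabilizing,
and remembering its position $t_*$ gives a proper morphism
\[
 \Delta\longrightarrow
 \cA'=\{(f',t_*,q,\bar v)\},\qquad f'\in\cG_{d-d',I\setminus I'} ,
\]
where $Q$ is unchanged. The map $\Delta\to Z$ factors through a proper
morphism $\cA'\to Z$. Let $Y$ be the reduced substack of
$\Delta\times_\cA\cP_\theta$ on which the tail has $K$-degree $\kappa'$.

Write $[C_{\cP_\theta|\cA}]=\sum m_\lambda[C_\lambda]$ with $C_\lambda$
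integral. Let $n_\lambda$ be the number of negative bubbles at a general
point of $C_\lambda$; it is positive by Lemma~\ref{bad}. Choosing one
bubble of type $\theta'$ there defines, by closure, a reduced cycle
$C_{\lambda,\theta'}$ in $F|_Y$. It is generically \'etale over
$C_\lambda$, of degree the number of choices. Put
\[
 \zeta_{\theta'}=\sum_\lambda\frac{m_\lambda}{n_\lambda}\,
 [C_{\lambda,\theta'}] .
\]
These cycles are $T$-invariant, and by construction
\begin{equation}\label{decomp}
 [C_{\cP_\theta|\cA}]=\sum_{\theta'\text{ negative}}
 (F|_Y\to F)_*\,\zeta_{\theta'} .
\end{equation}

Next we prepare to go down. Over $Y$ the sections supported on the tail
form subbundles $\cE''\subset\cE$ and $F''\subset F$, with fibres
\[
 H^0\big(C'',f^*\cO(a)(-\text{node})\big)^{m'}\quad\text{and}\quad
 H^0\big(C'',\hat f^*N_X(-\text{node})\big).
\]
The quotient $\cE/\cE''$ is pulled back from the bundle $\cE'$ on $\cA'$
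that is defined like $\cE$, with $f'$ in place of $f$. The argument for
Proposition~\ref{cone}(1) shows that $F\cap\cE''=F''$ in every fibre. So
$F/F''$ is a subbundle of $\cE/\cE''$. Its fibre is spanned by the images
of $k[t]/q$ and of the normal fields along $f'+v+w$, and so depends only
on the image of the point in $\cA'$.

Let $Y'$ be the reduced image of $Y$ in the Grassmann bundle of $\cE'$,
and $F'$ the tautological subbundle. Then $p:Y\to Y'$ is proper, the map
$Y'\to\cA'$ is injective on points, and $F/F''=p^*F'$. Let $W\subset F'$
be the closure of the image of the support of $\zeta_{\theta'}$, and put
\[
 \xi(\theta,\theta')=p_!(\alpha_{I'}\cap\zeta_{\theta'})\in A^T_*(W).
\]
The map $Y\to V$ and the $\ev_i$ with $i\notin I'$ factor through $Y'$.
Hence (\ref{decomp}) and Lemma~\ref{down} give
\begin{equation}\label{sum}
 \pi_*\big(\alpha_I\cap[\cP_\theta,F]\big)=
 \sum_{\theta'\text{ negative}}(Y'\to V)_*
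 \big(\alpha_{I\setminus I'}\cap0^!_{F'}\,\xi(\theta,\theta')\big).
\end{equation}

\subsection{Vanishing}
We write $\dim\xi=\dim\cA-\rk F''-\sum_{i\in I'}c_i$ for the dimension of
the class $\xi(\theta,\theta')$.

\begin{lemma}\label{dimension}
The image in $F'$ of a component of $\zeta_{\theta'}$ has dimension at
most $\dim\xi+1-\chi(\theta')$. The inequality is strict unless, at a
general point of the component, the chosen bubble is attached at a point
of $X^\circ$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{factor} at a general point of the component, with
$Q_1$ the full power of $t-t_*$ in $Q$. The component becomes a product.
Its second factor has dimension $\dim\cA_2$ and is not affected by going
down. We may therefore replace $\cA$ by the first factor, which need not
be standard, and assume that $Q$ is a power of $t-t_*$ along the
component. Then the chosen bubble is the only one, and $I=I'$. By
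Lemma~\ref{constant}(1),
\[
 \dim\xi-\rk F'=\sigma-\deg_0\dv\omega+\chi(\theta').
\]
Fix $t_*\in k$, and let $\Sigma$ be a smooth subvariety of the image in
$\cA'$ of the general points of the component with this value of $t_*$. It
suffices to show that $\dim\Sigma\le\sigma-\deg_0\dv\omega$, with strict
inequality if the attaching points lie outside $X^\circ$.

A point of $\Sigma$ is determined by the vector of Laurent series $f'+v$
modulo $Q^\ell$. Let $\cT$ be the module of sections of
$\hat f^*T_{\PP^N}$ on the main disc. It contains the translation fields
$\hat A^N$ with colength $(N+1)\deg_0H_\infty$. The tangent space of
$\Sigma$ embeds in $\cT/Q^\ell\hat A^N$. Since $\Sigma$ maps to $V$, the
correction $w$ exists over $\Sigma$. So the tangent space lies in the
kernel of the natural map
\[
 \cT/Q^\ell\hat A^N\longrightarrow\cN_0/Q^a\hat A^m .
\]
This map is well defined because $Q\cN_0\subset\hat A^m$, and it is
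surjective because the disc is affine. By (\ref{length}) its kernel has
dimension $\sigma-\deg_0\dv\omega$.

Evaluation at $t_*$ maps this kernel onto the tangent space of $X$ at the
attaching point. If the attaching points stay in $X\setminus X^\circ$,
then at a general point of $\Sigma$ the tangent space of $\Sigma$ does not
map onto it, and so is a proper subspace of the kernel.
\end{proof}

Thus $\xi(\theta,\theta')=0$ if $\chi(\theta')\ge2$. For $\chi(\theta')=1$
the class is a combination of the components of $W$ of dimension
$\dim\xi$, and we have to look at the multiplicities.

\begin{lemma}\label{transfer}
If $\chi(\theta')=1$ and $\xi(\theta',\theta')=0$, then
$\xi(\theta,\theta')=0$ for every negative $\theta$.
\end{lemma}

\begin{proof}
Take a general point of a component of $W$ of dimension $\dim\xi$. By
Lemma~\ref{dimension} the bubble was attached at a point of $X^\circ$. So
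$P_0$ and $q$ vanish at $t_*$ to the exact orders $d'$ and $ed'$. The
point therefore lies in the image of an \'etale chart
$\cA_1'\times\cA_2\supset U'\to\cA'$, formed as in
Proposition~\ref{factor}, in which $\cA_1$ is the standard stack for
$\theta'$. Over this chart $\Delta$ becomes $\Delta_1\times\cA_2$, and the
cycle of the normal cone is the product of the two cycles of normal cones.

Consider a component of the first cone that generically has a bubble of
type $\theta'$. This bubble accounts for all zeros of $Q_1$. So there is
no other bubble, the main disc lies in $X^\circ$, and the component lies
over $\cP_{\theta'}$. Whether its product with a component of the second
cone lies over $\cP_\theta$, and the number $n_\lambda$ of the product,
then depend only on the second component. Hence $\zeta_{\theta'}$ pulls
back to the product of the cycle $\zeta_{\theta'}$ of $\cP_{\theta'}$ with
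a cycle $\zeta_2$ of dimension $\dim\cA_2$ on the second cone.

By Lemma~\ref{down}, $\xi(\theta,\theta')$ pulls back to
$\xi(\theta',\theta')\times\zeta_2=0$. This is an equality in a Chow group
of top dimension, so the multiplicity in question is zero.
\end{proof}

\begin{prop}\label{vanish}
We have $\xi(\theta,\theta')=0$ for all negative $\theta,\theta'$.
Consequently $\langle\theta\rangle=0$ for every negative $\theta$.
\end{prop}

\begin{proof}
By the two lemmas it suffices to show $\xi(\theta,\theta)=0$ for negative
$\theta=(d,\kappa,I)$ of index $1$. We use induction on $d+|I|$.

In $\cP_\theta$ a bubble of degree $d$ with all the markings accounts for
all zeros of $Q$. Its main disc thus lies in $X^\circ$, and its type is
$\theta$ by (\ref{degrees}). So by induction only the term
$\theta'=\theta$ survives in (\ref{sum}). For this term the image of $Y'$
in $\cA'$ lies in
\[
 V_0=\big\{(t_*,\bar v)\ :\ \bar v\bmod Q^a\text{ is a jet of }
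 X^\circ\big\},\qquad Q=(t-t_*)^{\deg Q}.
\]
This is a smooth irreducible variety, proper over $V$, of dimension
\[
 1+\big(na+N(\ell-a)\big)\deg Q=1+\sigma=\dim\xi-\rk F' .
\]
As $Y'\to V_0$ is injective, (\ref{sum}) becomes
\[
 \pi_*\big(\alpha_I\cap[\cP_\theta,F]\big)=c\cdot(V_0\to V)_*[V_0],
\]
where $c\in\QQ$ is zero if and only if $\xi(\theta,\theta)=0$.

Apply $\mu$. On the left we get zero by Proposition~\ref{localize},
because $\chi(\theta)<2$. The fixed locus of $V_0$ is $X^\circ$. So on the
right we get $c$ divided by the product of the weights of the normal
bundle of $X^\circ$ in $V_0$. Hence $c=0$.

The last assertion follows from (\ref{sum}) and
Proposition~\ref{localize}.
\end{proof}

\subsection{The canonical class and curves through a point}
It remains to choose the embedding.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $j+2>H\cdot\beta$. The classes $H'$ with $H'-H$ ample and
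$H'\cdot\beta<j+2$ form a nonempty open subset of the ample cone. As $H'$
ranges over a small ball in it, only finitely many numerical classes of
effective curves have degree less than $j+2$. So we can choose $H'$
rational and such that $\beta$ is the only effective class of degree
$H'\cdot\beta$.

Write $H'=\varepsilon L$ with $L$ very ample, and embed $X$ by $L$. The
divisor $K+\varepsilon L=(K+H)+(H'-H)$ is big, so the assumption of this
section holds. We may assume that $\beta$ is effective and that
$\theta=(L\cdot\beta,K\cdot\beta,\{1,\dots,r\})$ has index $j+2$, since
otherwise the invariant vanishes trivially. Then $\theta$ is negative, and
the invariant equals $\langle\theta\rangle$. This is zero by
Proposition~\ref{vanish}.
\end{proof}

\begin{cor}\label{lift}
Let $X$ be the special fibre of a smooth projective scheme over a discrete
valuation ring with residue field $k$ and fraction field of characteristic
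zero. The following are equivalent.
\begin{enumerate}
\item $K_X$ is not pseudo-effective.
\item The geometric generic fibre is uniruled.
\item $\langle\pt,\alpha_1,\dots,\alpha_r\rangle_\beta\ne0$ for some
$\beta\neq0$ and some Chow classes $\alpha_i$ on $X$ of positive
codimension.
\end{enumerate}
\end{cor}

\begin{proof}
Pseudo-effectivity specializes, by semicontinuity of $h^0$. So (1) implies
(2) by \cite{BDPP}. Given (2), the proof of the Koll\'ar--Ruan theorem
yields a nonzero invariant of the generic fibre whose insertions are a
point and powers of a relatively ample class. By deformation invariance
\cite{Po} it is a finite sum of invariants of $X$ with the corresponding
insertions. This gives (3). Finally, (3) implies (1) by
Theorem~\ref{main} with $H=0$.
\end{proof}

\begin{rem}
1) The divisor $E$ enters only in Lemma~\ref{bad}. That it is an
\emph{adjoint} divisor is used to conclude that negative bubbles have
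positive index, and this cannot be dispensed with. On the Hirzebruch
surface $\mathbb F_2$ the sum of a fibre and the negative section has
$\langle\pt\rangle_\beta=1$, although it has degree $-1$ on that section.

2) We do not know whether (1) implies (3) in Corollary~\ref{lift} when $X$
does not lift. The components of the normal cone without bubbles give an
effective cycle on $V$. But $T$ acts there with weights of both signs, so
its effectivity does not determine the sign of $\mu$.
\end{rem}

\end{document}
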